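\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage[margin=32mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Spr}{Spr}
\DeclareMathOperator{\pr}{pr}
\newcommand{\dimH}{\dim_{\mathrm H}}
\newcommand{\dimL}{\dim_{\mathrm L}}
\newcommand{\dimA}{\dim_{\mathrm{aff}}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\begin{document}

\title{On the absolute continuity of typical self-affine measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We remove the bound $1/2$ on the norms from the theorems of Falconer and of Jordan, Pollicott and Simon on typical affine iterated function systems, at the price of one scalar parameter. In particular, in every dimension $d$, for any distinct translations and almost every tuple of contracting matrices, a self-affine measure of Lyapunov dimension greater than $d$ is absolutely continuous, and a self-affine set of affinity dimension greater than $d$ has positive Lebesgue measure. The proof replaces transversality by the structure theorem for normal $1$-currents, applied in a jet space adapted to the Oseledets splitting.

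\medskip
\noindent\textsc{Keywords:} Self-affine measure, absolute continuity, Lyapunov dimension, normal current, Carnot group.
\end{abstract}

\maketitle

\section{Introduction}

Falconer determined in~\cite{Fal88} the dimension of a typical self-affine set. Let $A=(A_1,\dots,A_m)$ be invertible $d\times d$ matrices with $\|A_i\|<1$, let $a=(a_1,\dots,a_m)\in(\R^d)^m$, and for $\omega\in\Sigma:=\{1,\dots,m\}^{\Z}$ put
\[
 \Pi_{A,a}(\omega):=\sum_{n\ge0}A_{\omega_0}\cdots A_{\omega_{n-1}}a_{\omega_n}.
\]
The set $K_{A,a}:=\Pi_{A,a}(\Sigma)$ is the attractor of the maps $x\mapsto A_ix+a_i$. For each ergodic shift-invariant probability measure $\PP$ on $\Sigma$ it carries the measure $\mu_{A,a}:=(\Pi_{A,a})_\#\PP$, which is called \emph{self-affine} when $\PP$ is a Bernoulli measure. In terms of the affinity and Lyapunov dimensions, recalled in Section~\ref{sc:setup}, the expected behaviour is
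\begin{align}
 \dimH K_{A,a}&=\min\{d,\dimA A\},&&\text{and}\quad \Lcal^d(K_{A,a})>0\ \text{ if }\dimA A>d;\label{eq:set}\\
 \dimH\mu_{A,a}&=\min\{d,\dimL(A,\PP)\},&&\text{and}\quad \mu_{A,a}\ll\Lcal^d\ \text{ if }\dimL(A,\PP)>d.\label{eq:meas}
\end{align}
By Falconer's theorem and its extensions by Solomyak~\cite{Sol98} and by Jordan, Pollicott \& Simon~\cite{JPS07}, both statements hold for almost every $a$, provided that $\|A_i\|<1/2$ for all $i$.

The bound $1/2$ guarantees transversality, and beyond it varying the translations is not enough. For two maps of the line with common ratio $(\sqrt5-1)/2$ and equal weights, the measure is singular for every $a$ by a theorem of Erd\H{o}s~\cite{Erd39}; see~\cite{Edg92} for counterexamples to~\eqref{eq:set}. The problem is therefore whether~\eqref{eq:set} and~\eqref{eq:meas} hold almost everywhere in the whole space of contracting systems, where the matrices vary too. For two maps of the line with a common ratio, the corresponding question is that of the almost sure absolute continuity of Bernoulli convolutions, which was answered by Solomyak~\cite{Sol95}.

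Much is known about the dimension. B\'ar\'any, K\"aenm\"aki \& Koivusalo~\cite{BKK18} treated fixed translations and almost all matrices in a region of transversality. Hochman's work on the line~\cite{Hoc14}, extended to ergodic measures in~\cite{JR21}, led to dimension formulas for self-affine sets and measures under irreducibility and separation hypotheses, first in the plane~\cite{BHR19,HR22}, then in $\R^3$~\cite{Rap24,MS23}, and recently in $\R^d$ by Li, Pan \& Zhang~\cite{LPZ26}. For diagonal matrices see~\cite{Rap26}.

Full dimension does not imply absolute continuity, however. Building on a method of Shmerkin~\cite{Shm14}, almost sure absolute continuity in the supercritical region was proved for self-similar measures on the line by Saglietti, Shmerkin \& Solomyak~\cite{SSS18}, and for orientation-preserving similarities of the plane by Solomyak \& \'Spiewak~\cite{SS23}. Homogeneous self-similar measures in higher dimensions are treated in~\cite{Sol25}. These proofs use a convolution structure which comes from the commutativity of the linear parts. There are also explicit absolutely continuous self-similar measures in all dimensions~\cite{KK24}, and results for diagonal planar systems in a region of transversality~\cite{Shm06}.

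Here we solve the problem in every dimension. It turns out to be enough to multiply all the matrices by a common scalar.

\begin{theorem}\label{thm:main}
Let $A_1,\dots,A_m\in\mathrm{GL}_d(\R)$ satisfy $\|A_i\|\le1$, and let $\PP$ be an ergodic measure for which $A$ has $d$ distinct Lyapunov exponents.
\begin{enumerate}[(i)]
\item For almost every $a\in(\R^d)^m$, the system $(tA,a)$ satisfies~\eqref{eq:meas} for almost every $t\in(0,1)$.
\item If $\PP$ is a Bernoulli measure and $A$ is strongly irreducible, this is true for every $a$ with pairwise distinct entries.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:generic}
Let $d\ge1$ and $m\ge2$, let $a_1,\dots,a_m\in\R^d$ be pairwise distinct, and let $\PP$ be a Bernoulli measure. Then~\eqref{eq:set} and~\eqref{eq:meas} hold for Lebesgue-almost every $A$ with $\max_i\|A_i\|<1$.
\end{theorem}

Bernoulli measures are always assumed to have positive weights. The main new assertions are absolute continuity and positivity of Lebesgue measure for non-conformal systems. The dimension formulas in Theorem~\ref{thm:generic} overlap with the works quoted above, although the proof is different. The one in Theorem~\ref{thm:main}(i) needs neither independence nor irreducibility. The hypothesis on the exponents cannot simply be dropped: if $m=2$ and $A_1=A_2=\mathrm{Id}$, every attractor lies on a line. It can be weakened, see Theorem~\ref{thm:general} and Remark~\ref{rmk:similar}.

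Our starting point is the proof of Cheeger's conjecture by De~Philippis, Marchese \& Rindler~\cite{DMR17}. To show that an image measure is absolutely continuous, they push forward families of curves, turn these into normal $1$-currents with independent directions, and apply the structure theorem of~\cite{DR16}. We do this with the curves $t\mapsto(t,\Pi_{tA,a}(\omega))$. Their directions are not known to be independent, since curves through a common point may be tangent, to different orders in different directions. We show that the orders of tangency define a flag made of Oseledets spaces, which does not move with $t$. This flag determines a jet space in which the lifted curves do have independent horizontal directions, unless some order is infinite. In that case analyticity shows that the point determines the symbol $\omega_0$, which is impossible when the entropy is supercritical.

Jet spaces are Carnot groups, where the structure theorem is due to De~Philippis, Gervani, Massaccesi \& Vittone~\cite{DGMV26}, after the work~\cite{DMMPR25} on the converse of Pansu's theorem. We include a proof of the case we need. Two other ingredients have precedents in dimension theory. Higher derivatives in the parameter replace transversality in~\cite{Hoc14}, and in~\cite{HR22,Rap24} a drop of dimension forces an Oseledets space to be a function of the point.

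\section{Setup}\label{sc:setup}

\subsection{Self-affine sets and measures}
We write $\sigma$ for the left shift on $\Sigma$, $h(\PP)$ for the entropy, and $\omega^-:=(\omega_n)_{n<0}$ for the past of $\omega$. For a word $u=u_0\cdots u_{n-1}$ we put $A_u:=A_{u_0}\cdots A_{u_{n-1}}$. The orthogonal projection onto a subspace $V$ is $\pr_V$.

The \emph{singular value function} of $M\in\mathrm{GL}_d(\R)$ is
\[
 \varphi^\alpha(M):=\|\wedge^kM\|^{k+1-\alpha}\,\|\wedge^{k+1}M\|^{\alpha-k}\qquad\text{for }k\le\alpha\le k+1\le d,
\]
and $\varphi^\alpha(M):=|\det M|^{\alpha/d}$ for $\alpha\ge d$. Set
\[
 \Psi_A(\alpha):=\lim_{n\to\infty}\frac1n\log\sum_{|u|=n}\varphi^\alpha(A_u),\qquad
 \Phi_{A,\PP}(\alpha):=\lim_{n\to\infty}\frac1n\int\log\varphi^\alpha(A_{\omega_0}\cdots A_{\omega_{n-1}})\dd\PP.
\]
Replacing $A$ by $tA$ adds $\alpha\log t$ to both functions. For contracting $A$ they are continuous and strictly decreasing. The \emph{affinity dimension} $\dimA A$ is the zero of $\Psi_A$, and the \emph{Lyapunov dimension} $\dimL(A,\PP)$ is the zero of $h(\PP)+\Phi_{A,\PP}$. One always has $\dimH K_{A,a}\le\dimA A$, see~\cite{Fal88}.

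By Oseledets' theorem there are \emph{Lyapunov exponents} $\lambda_1>\dots>\lambda_s$ and, for $\PP$-almost every $\omega$, a measurable splitting $\R^d=E_1(\omega)\oplus\dots\oplus E_s(\omega)$ such that $A_{\omega_0}E_l(\sigma\omega)=E_l(\omega)$ and, for $v\in E_l(\omega)\setminus\{0\}$,
\[
 \frac1n\log|A_{\omega_{-n}}\cdots A_{\omega_{-1}}v|\to\lambda_l,\qquad
 \frac1n\log|(A_{\omega_0}\cdots A_{\omega_{n-1}})^{-1}v|\to-\lambda_l .
\]
The splitting is the same for $A$ and for $tA$. Put $d_l:=\dim E_l$ and $n_j:=d_1+\dots+d_j$. The function $\Phi_{A,\PP}$ vanishes at $0$ and has slope $\lambda_j$ on $[n_{j-1},n_j]$. For $S\subset\{1,\dots,s\}$ let $E_S:=\bigoplus_{l\in S}E_l$. The space $V_j:=\bigoplus_{l>j}E_l$ depends only on $\omega^-$, and $U_j:=\bigoplus_{l\le j}E_l$ depends only on $(\omega_n)_{n\ge0}$.

An \emph{invariant subbundle} is a measurable family of subspaces $W(\omega)\subset\R^d$ with
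\begin{equation}\label{eq:inv}
 A_{\omega_0}W(\sigma\omega)\subset W(\omega)\qquad\text{for $\PP$-a.e.\ $\omega$.}
\end{equation}
The dimensions of the two sides have the same integral, so equality holds in~\eqref{eq:inv}. Applying Oseledets' theorem to the restriction of the cocycle to $W$ gives
\begin{equation}\label{eq:split}
 W=\bigoplus_{l}\,(W\cap E_l)\qquad\text{$\PP$-almost everywhere.}
\end{equation}

Let $\PP^-_\omega$ be the conditional measure of $\PP$ given the past. For contracting $A$ and $0\le j\le s$ consider the conditional entropies
\[
 h_j:=H_\PP\bigl(\omega_0\bigm|\omega^-,\ \pr_{V_j(\omega)^\perp}\Pi_{A,a}(\omega)\bigr),
\]
which satisfy $h(\PP)=h_0\ge h_1\ge\dots\ge h_s\ge0$. We need the following Ledrappier--Young formula of Feng~\cite[Theorems~1.2--1.4]{Fen23}; see~\cite{BK17} for earlier cases.

\begin{theorem}\label{thm:Feng}
Let $A$ be contracting, let $\PP$ be ergodic, and put
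\[
 \theta_j:=\sum_{l=1}^j\frac{h_{l-1}-h_l}{|\lambda_l|}.
\]
Then $\mu_{A,a}$ is exact dimensional of dimension $\theta_s$. For $1\le j\le s$ and $\PP$-almost every $\omega$, the measure $(\pr_{V_j(\omega)^\perp}\circ\Pi_{A,a})_\#\PP^-_\omega$ is exact dimensional of dimension $\theta_j$.
\end{theorem}

\subsection{Conditional measures}
Let $\eta$ be a probability measure on $\Sigma$ and let $Y\colon\Sigma\to\R^n$ be a bounded Borel map. The \emph{spread} $\Spr(Y;\eta)$ is the smallest linear subspace containing $Y(\omega')-Y(\omega'')$ for $\eta\otimes\eta$-almost every $(\omega',\omega'')$. It is the range of the covariance matrix of $Y$, so it depends measurably on any parameters. For linear maps $L$ we have $\Spr(LY;\eta)=L\Spr(Y;\eta)$.

We shall disintegrate a measure $\eta$ with respect to maps $p_t$ which are jointly Borel in $(t,\omega)$. This is always done by disintegrating $\Lcal^1\otimes\eta$ with respect to $(t,\omega)\mapsto(t,p_t(\omega))$. The resulting conditional measures are jointly Borel, and for almost every $t$ they are the conditional measures of $\eta$ given $p_t$. When applying Fubini's theorem we also use that the absolutely continuous measures form a Borel set in the weak topology.

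\subsection{Products of random matrices}
The tuple $A$ is \emph{strongly irreducible} if no subspace other than $\{0\}$ and $\R^d$ has a finite orbit under the group generated by the $A_i$. The first lemma is a variant of Furstenberg's classical argument that stationary measures do not charge subspaces.

\begin{lemma}\label{lem:position}
Let $A$ be strongly irreducible and let $\PP$ be a Bernoulli measure. Then, for every $v\ne0$ and every $l$, we have $v\notin U_{l-1}(\omega)\oplus V_l(\omega)$ for $\PP$-almost every $\omega$.
\end{lemma}

\begin{proof}
Let $p_i$ be the weights of $\PP$. Suppose that $\eta$ is a finite measure on a projective space which is stationary, that is, $\eta=\sum_ip_i(M_i)_\#\eta$ for some invertible linear maps $M_i$. We claim that $\eta$ is a countable sum of non-zero measures, each of which is carried by a subspace $L$ with finite orbit and vanishes on the proper subspaces of $L$.

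Indeed, let $r$ be the least dimension of a subspace of positive measure. Distinct $r$-dimensional subspaces meet in null sets, so the function $f(L):=\eta(L)$ on such subspaces is summable. It satisfies $f=\sum_ip_if\circ M_i^{-1}$, and by strict convexity of the $\ell^2$-norm $f\circ M_i^{-1}=f$ for all $i$. Hence the countably many $L$ with $f(L)>0$ have finite orbits, and their union is invariant. The restriction of $\eta$ to the complement of this union is stationary and vanishes on all subspaces of dimension $r$. The claim follows by induction.

View $U_{l-1}$ and $V_l$ as points of the projective spaces of $\wedge^{n_{l-1}}\R^d$ and $\wedge^{d-n_l}\R^d$. They are independent, and their laws are stationary for the matrices $A_i$ and $A_i^{-1}$ respectively. Take one summand $\eta^\pm$ of each law, carried by $L^\pm$. The subspace
\[
 \{x\in\R^d: x\wedge u\wedge w=0\text{ for all }u\in L^+,\ w\in L^-\}
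\]
has a finite orbit. It is not $\R^d$, because $U_{l-1}+V_l$ is almost surely a direct sum different from $\R^d$. Thus it is $\{0\}$, and the bilinear map $(u,w)\mapsto v\wedge u\wedge w$ does not vanish on $L^+\times L^-$. For $u$ outside a proper subspace of $L^+$, its zeros $w$ form a proper subspace of $L^-$. So it is non-zero $\eta^+\otimes\eta^-$-almost everywhere, as required.
\end{proof}

We call $A$ \emph{Zariski dense} if the Zariski closure of the semigroup it generates, which is a group, contains $\mathrm{SL}_d(\R)$. This property passes to $tA$ and to the tuple $A^{(N)}:=(A_u)_{|u|=N}$. For $m\ge2$ it is well known to hold outside a countable union of proper algebraic sets, hence almost everywhere. A Zariski dense tuple acts strongly irreducibly and proximally on every $\wedge^k\R^d$, see~\cite{GM89}. Consequently, for every Bernoulli measure the following holds, see~\cite[Chapters~III and~IV]{BL85}:
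\begin{enumerate}[(a)]
\item there are $d$ distinct Lyapunov exponents;
\item on the projective space of $\wedge^k\R^d$, the law of $A_{\omega_0}\cdots A_{\omega_{n-1}}x$ converges weakly, uniformly in $x$, to a measure which vanishes on all hyperplanes.
\end{enumerate}

The next lemma lets us pass from measures to sets. It is a simple version of the variational principle of Morris \& Sert~\cite{MS23}.

\begin{lemma}\label{lem:approx}
Let $A$ be Zariski dense with $\|A_i\|\le1$, let $\alpha\ge0$ and let $\beta<\Psi_A(\alpha)$. Then there are $N\ge1$ and a Bernoulli measure $\PP'$ over the alphabet $\{1,\dots,m\}^N$ such that
\[
 h(\PP')+\Phi_{A^{(N)},\PP'}(\alpha)>N\beta .
\]
\end{lemma}

\begin{proof}
Choose $C>0$ with $\|\wedge^kA_i^{-1}\|\le e^C$ for all $i$ and $k$, and let $\varepsilon>0$. By (b) and compactness there are $\ell\ge1$ and $c\in(0,1)$ such that, for all $k$ and all unit vectors $x,\xi\in\wedge^k\R^d$, the inequality $|\xi\cdot(\wedge^kA_w)x|\ge c$ fails for at most a proportion $\varepsilon$ of the words $w$ of length $\ell$. Let $u$ be a word of length $n$, put $N:=n+\ell$, and let $\xi$ be a top right singular vector of $\wedge^kA_u$. Then $|(\wedge^kA_u)y|\ge\|\wedge^kA_u\|\,|\xi\cdot y|$ for all $y$, and so for every unit vector $x$
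\begin{equation}\label{eq:increment}
 m^{-\ell}\sum_{|w|=\ell}\log|(\wedge^kA_{uw})x|\ge\log\|\wedge^kA_u\|+\log c-\varepsilon CN .
\end{equation}

Let $Z_n:=\sum_{|u|=n}\varphi^\alpha(A_u)$ and $p_u:=\varphi^\alpha(A_u)/Z_n$, and let $\PP'$ give the letter $uw$ the weight $m^{-\ell}p_u$. Applying~\eqref{eq:increment} to the independent factors of a product, one after the other, we obtain
\[
 \Phi_{A^{(N)},\PP'}(k)\ge\sum_up_u\log\|\wedge^kA_u\|+\log c-\varepsilon CN\qquad(0\le k\le d).
\]
Now $\log\varphi^\alpha$ is a combination of the functions $\log\|\wedge^k\cdot\|$ with non-negative coefficients of sum $\max\{1,\alpha/d\}$. Moreover $h(\PP')\ge\log Z_n-\sum_up_u\log\varphi^\alpha(A_u)$. Therefore
\[
 h(\PP')+\Phi_{A^{(N)},\PP'}(\alpha)\ge\log Z_n+\max\{1,\alpha/d\}\,(\log c-\varepsilon CN).
\]
It remains to take $\varepsilon$ small and then $n$ large.
\end{proof}

\subsection{Horizontal currents in jet spaces}\label{sc:jets}
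Fix integers $k_1,\dots,k_q\ge1$. Let $\G$ be the space of pairs $(t,z)$, where $t\in\R$ and $z=(z_{c,k})$ is a real array indexed by $1\le c\le q$ and $0\le k<k_c$. Define a nilpotent linear map $D$ by $(Dz)_{c,k}:=z_{c,k+1}$, where $z_{c,k_c}:=0$. With the product
\[
 (t,z)(t',z'):=(t+t',\,e^{t'D}z+z')
\]
and the dilations $\delta_r(t,z):=(rt,(r^{k_c-k}z_{c,k}))$, the space $\G$ is a Carnot group. Its horizontal left-invariant vector fields are spanned by
\[
 X_0:=\partial_t+Dz\cdot\nabla_z,\qquad X_c:=\partial_{z_{c,k_c-1}}\quad(1\le c\le q).
\]
Lebesgue measure, denoted by $\Lcal$, is a Haar measure. We write $\|x\|$ for the Carnot--Carath\'eodory distance from $x$ to the origin and $B(x,r):=\{y:\|x^{-1}y\|<r\}$. Then $\Lcal(B(x,r))$ is a constant multiple of $r^Q$, where $Q$ is the homogeneous dimension.

Let $\nu$ be a finite positive measure on $\G$ with compact support, and let $v=(v^0,\dots,v^q)$ be a bounded Borel map. We call $v\nu$ a \emph{horizontal normal $1$-current} if there is a finite signed measure $\partial(v\nu)$ with compact support such that
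\[
 \int\sum_{c=0}^qv^cX_c\psi\dd\nu=\int\psi\dd\partial(v\nu)\qquad\text{for all }\psi\in C^\infty(\G).
\]
This class is stable under linear combinations and under multiplication by smooth functions.

We recall some classical harmonic analysis. By~\cite[Theorem~2.1]{Fol75}, the operator $\sum_{c=0}^qX_c^2$ has a fundamental solution $\Gamma$ which is smooth away from the origin and homogeneous of degree $2-Q$. (If $Q=2$, then $\G=\R^2$ and we take the logarithmic kernel.) Fix $\phi\in C_c^\infty(\G)$ with $\phi\ge0$, $\int\phi=1$ and $\phi>0$ on the closure of $B(0,2)$. Then $w:=\phi*\Gamma$ is smooth and $\sum_cX_c^2w=\phi$. By homogeneity and the mean value inequality~\cite[Chapter~1]{FS82},
\begin{equation}\label{eq:w}
 |X_iw(x)|\le\frac{C}{(1+\|x\|)^{Q-1}},\qquad
 \bigl|X_cX_iw(x)-\mathbf 1_{\{\|x\|>1\}}X_cX_i\Gamma(x)\bigr|\le\frac{C}{(1+\|x\|)^{Q+1}} .
\end{equation}
Put $w_{x,r}(y):=r^{2-Q}w(\delta_{1/r}(x^{-1}y))$ and, for a finite signed measure $\rho$,
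\[
 R_{ic}\rho(x):=\sup_{r>0}\Bigl|\int X_cX_iw_{x,r}\dd\rho\Bigr| .
\]
The function $X_cX_i\Gamma$ is an $L^2$-bounded Calder\'on--Zygmund kernel~\cite[Section~1]{Fol75}. By~\eqref{eq:w}, $R_{ic}$ is dominated by the associated maximal truncated singular integral plus a multiple of the Hardy--Littlewood maximal operator. Both are of weak type $(1,1)$, see~\cite[Chapter~I, \S3 and \S7]{Ste93}. Hence
\begin{equation}\label{eq:weak}
 \Lcal(\{R_{ic}\rho>\lambda\})\le C\,|\rho|(\G)/\lambda\qquad\text{for all }\lambda>0 .
\end{equation}
The inequality passes from $L^1$-functions to measures by mollification and Fatou's lemma, since each kernel $X_cX_iw_{x,r}$ is bounded and continuous.

\section{Proof of the main theorems}

Absolute continuity will come from the following structure theorem. When all $k_c=1$ it is essentially~\cite[Corollary~1.12]{DR16}, the result used in~\cite{DMR17}. In general it is a consequence of~\cite[Theorem~1.2]{DGMV26}. The proof below uses the same weak-type estimates as those papers, but replaces their blow-up by a reverse weak-type inequality in the manner of Stein~\cite{Ste69}.

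\begin{theorem}\label{thm:structure}
Let $v_0\nu,\dots,v_q\nu$ be horizontal normal $1$-currents in $\G$. Then the restriction of $\nu$ to the set where $v_0,\dots,v_q$ are linearly independent is absolutely continuous with respect to $\Lcal$.
\end{theorem}

\begin{proof}
Suppose not, and let $\varepsilon>0$. Let $v$ be the matrix with rows $v_i$. The invertible matrices are covered by countably many sets of the form $\{M:|M_0M-\mathrm{Id}|<\varepsilon\}$. So, after replacing the $v_i$ by constant linear combinations, we find a compact set $K$ with $\Lcal(K)=0$, $\nu(K)>0$ and $|v-\mathrm{Id}|<\varepsilon$ on $K$. Let $\nu_0$ be the restriction of $\nu$ to $K$. Take a smooth function $0\le\chi\le1$, equal to $1$ on $K$, with support so close to $K$ that
\[
 \chi v\,\nu=\mathrm{Id}\,\nu_0+(\rho_{ic})_{i,c},\qquad|\rho_{ic}|(\G)\le2\varepsilon\,\nu(K).
\]
Put $\beta_i:=\partial(\chi v_i\nu)$. Testing the $i$th current with $\psi=X_iw_{x,r}$ and summing over $i$ gives
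\[
 r^{-Q}\!\int\phi(\delta_{1/r}(x^{-1}y))\dd\nu_0(y)
 =\sum_i\int X_iw_{x,r}\dd\beta_i-\sum_{i,c}\int X_cX_iw_{x,r}\dd\rho_{ic}.
\]
Let $\mathcal M(x)$ be the supremum of the left-hand side over $r>0$. By~\eqref{eq:w},
\[
 \mathcal M\le f+\sum_{i,c}R_{ic}\rho_{ic},\qquad f(x):=C\sum_i\int\|x^{-1}y\|^{1-Q}\dd|\beta_i|(y).
\]
Let $B_0$ be a ball containing the unit neighbourhood of $K$. Since $f\in L^1(B_0)$, we have $\lambda\Lcal(B_0\cap\{f>\lambda\})\to0$ as $\lambda\to\infty$. Together with~\eqref{eq:weak} this yields
\begin{equation}\label{eq:upper}
 \limsup_{\lambda\to\infty}\ \lambda\,\Lcal(B_0\cap\{\mathcal M>\lambda\})\le C\varepsilon\,\nu(K),
\end{equation}
where $C$ depends only on $\G$ and $\phi$.

On the other hand, since $\Lcal(K)=0$, the $5r$-covering lemma shows that
\[
 \limsup_{r\to0}r^{-Q}\nu_0(B(y,r))=\infty\qquad\text{for $\nu_0$-a.e.\ $y$.}
\]
Fix $\lambda>\nu(K)$. For such a point $y\in K$, the radii with $\nu_0(B(y,r))>\lambda r^Q$ form a non-empty subset of $(0,1)$. Choose one of them, $r_y$, larger than half their supremum. Then $\nu_0(B(y,5r_y))\le\lambda(5r_y)^Q$. The covering lemma provides disjoint balls $B(y_n,r_n)$ of this family with
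\[
 \nu(K)\le\sum_n\nu_0(B(y_n,5r_n))\le5^Q\lambda\sum_nr_n^Q .
\]
These balls lie in $B_0$. For $x\in B(y_n,r_n)$ we have $B(y_n,r_n)\subset B(x,2r_n)$, and so $\mathcal M(x)>\lambda\inf_{B(0,2)}\phi$. Thus the left-hand side of~\eqref{eq:upper} is at least $c\,\nu(K)$, where $c>0$ depends only on $\G$ and $\phi$. For small $\varepsilon$ this is a contradiction.
\end{proof}

We apply the theorem to the currents carried by the jets of a random curve.

\begin{lemma}\label{lem:jets}
Let $\eta$ be a probability measure on $\Sigma$. Let $y\colon(0,1)\times\Sigma\to\R^q$ be smooth in the first variable, with $y$ and all its derivatives jointly continuous. For $k_1,\dots,k_q\ge1$ put
\[
 Z_t(\omega):=\bigl(\partial_t^ky_c(t,\omega)\bigr)_{1\le c\le q,\ 0\le k<k_c},\qquad
 b_t(\omega):=\bigl(\partial_t^{k_c}y_c(t,\omega)\bigr)_{1\le c\le q}.
\]
Let $T\subset(0,1)$ be measurable. Suppose that, for almost every $t\in T$, almost every conditional measure $\eta'$ of $\eta$ given $Z_t$ satisfies $\Spr(b_t;\eta')=\R^q$. Then $y(t,\cdot)_\#\eta\ll\Lcal^q$ for almost every $t\in T$.
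\end{lemma}

\begin{proof}
Fix $J=[t_0,t_1]\subset(0,1)$ and put $\gamma(t,\omega):=(t,Z_t(\omega))\in\G$. For $\psi\in C^\infty(\G)$,
\[
 \frac{\mathrm d}{\mathrm dt}\psi(\gamma(t,\omega))=X_0\psi(\gamma(t,\omega))+\sum_{c=1}^qb_{t,c}(\omega)\,X_c\psi(\gamma(t,\omega)).
\]
Let $\nu:=\gamma_\#(\Lcal^1|_J\otimes\eta)$, and let $\eta_x$ be the conditional measure on $\Sigma$ over the point $x=(t,z)$. For a cylinder set $C\subset\Sigma$ define
\[
 v_C(x):=\int_C(1,b_t)\dd\eta_x\in\R^{1+q}.
\]
This map is bounded, and
\[
 \int\sum_{c=0}^qv_C^cX_c\psi\dd\nu=\int_C\bigl[\psi(\gamma(t_1,\omega))-\psi(\gamma(t_0,\omega))\bigr]\dd\eta(\omega).
\]
Hence $v_C\nu$ is a horizontal normal $1$-current.

For $\nu$-almost every $x=(t,z)$ with $t\in T$, the vectors $v_C(x)$ span $\R^{1+q}$. Indeed, if $(\xi_0,\xi)$ is orthogonal to all of them, then $\xi_0+\xi\cdot b_t=0$ holds $\eta_x$-almost everywhere. The hypothesis gives $\xi=0$, and then $\xi_0=0$. There are only countably many $(q+1)$-tuples of cylinders, so by Theorem~\ref{thm:structure} the restriction of $\nu$ to $\{t\in T\}$ is absolutely continuous. Its slices $(Z_t)_\#\eta$ are then absolutely continuous for almost every $t\in T\cap J$, and so are their marginals $y(t,\cdot)_\#\eta$.
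\end{proof}

To cover the iterates of a system as well, we allow polynomial translations. Let $A_i\in\mathrm{GL}_d(\R)$ with $\|A_i\|\le1$, let $\PP$ be ergodic, let $N\ge1$, and let $a_i\colon\R\to\R^d$ be polynomials of degree less than $N$. We make two assumptions:
\begin{enumerate}
\item[(H1)] For each $l$, the only invariant subbundles contained in $E_l$ are $\{0\}$ and $E_l$.
\item[(H2)] For $\PP$-almost every $\omega$, all $i\ne i'$ and all $l$, the polynomial $a_i-a_{i'}$ takes a value outside $U_{l-1}(\omega)\oplus V_l(\omega)$.
\end{enumerate}
By~\eqref{eq:split} and (H1), every invariant subbundle is one of the $E_S$.

Let $g_t:=\Pi_{t^NA,\,a(t)}$, and let $h_j(t)$ be the entropies of the system $(t^NA,a(t))$. The function $t\mapsto g_t(\omega)$ is a power series converging in $(-1,1)$, its derivatives $g_t^{(k)}(\omega)$ are jointly continuous, and
\begin{equation}\label{eq:selfaff}
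 g_t(\omega)=a_{\omega_0}(t)+t^NA_{\omega_0}g_t(\sigma\omega).
\end{equation}
The heart of the proof is the following dichotomy.

\begin{lemma}\label{lem:dichotomy}
Assume \textup{(H1)} and \textup{(H2)}, and let $1\le j\le s$. For almost every $t\in(0,1)$, either $h_j(t)=0$, or the measure $(\pr_{V_j(\omega)^\perp}\circ g_t)_\#\PP^-_\omega$ is absolutely continuous on $V_j(\omega)^\perp$ for $\PP$-almost every $\omega$.
\end{lemma}

\begin{proof}
Write $V:=V_j$ and $p_t(\omega):=(\omega^-,\pr_{V(\omega)^\perp}g_t(\omega))$. Let $\PP^t_\omega$ be the conditional measure of $\PP$ given $p_t$; we discard a null set of parameters so that these measures are jointly Borel. By~\eqref{eq:selfaff} and the identity $A_{\omega_0}V(\sigma\omega)=V(\omega)$, the maps $p_t\circ\sigma$ and $(p_t,\omega_0)$ generate the same $\sigma$-algebra up to null sets. Hence, if $\eta^t_\omega$ is the normalized restriction of $\PP^t_\omega$ to $\{\omega':\omega'_0=\omega_0\}$, then
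\begin{equation}\label{eq:cond}
 \eta^t_\omega\ll\PP^t_\omega\qquad\text{and}\qquad\sigma_\#\eta^t_\omega=\PP^t_{\sigma\omega}\qquad\text{for $\PP$-a.e.\ $\omega$.}
\end{equation}
For a pair $(\omega',\omega'')$ we use the notation
\[
 \Delta(\tau):=g_\tau(\omega')-g_\tau(\omega''),\qquad\widetilde\Delta(\tau):=g_\tau(\sigma\omega')-g_\tau(\sigma\omega'').
\]

\step{Step 1. The flag of tangencies.}
Define
\[
 W^t_0(\omega):=V(\omega),\qquad W^t_k(\omega):=W^t_{k-1}(\omega)+\Spr\bigl(g_t^{(k)};\PP^t_\omega\bigr)\quad(k\ge1).
\]
These spaces are functions of $p_t(\omega)$. For almost every $\omega$ and $\PP^t_\omega\otimes\PP^t_\omega$-almost every pair,
\begin{equation}\label{eq:flag}
 \Delta^{(k)}(t)\in W^t_k(\omega)\qquad\text{for all }k\ge0 .
\end{equation}
For $\eta^t_\omega\otimes\eta^t_\omega$-almost every pair we have both~\eqref{eq:flag} and $A_{\omega_0}\widetilde\Delta(\tau)=\tau^{-N}\Delta(\tau)$ for all $\tau\in(0,1)$. Leibniz' rule then gives
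\begin{equation}\label{eq:leibniz}
 A_{\omega_0}\widetilde\Delta^{(k)}(t)-t^{-N}\Delta^{(k)}(t)\in W^t_{k-1}(\omega)\qquad\text{for all }k\ge1 .
\end{equation}
By~\eqref{eq:cond}, $\Spr(g_t^{(k)};\PP^t_{\sigma\omega})$ is the smallest subspace containing $\widetilde\Delta^{(k)}(t)$ for almost all of these pairs. It follows by induction on $k$ that $A_{\omega_0}W^t_k(\sigma\omega)\subset W^t_k(\omega)$.

Thus $W_k^t$ is an invariant subbundle, and $W^t_k=E_{S_k(t)}$ almost everywhere for a non-decreasing sequence of sets $S_k(t)\subset\{1,\dots,s\}$. There are only countably many such sequences. We may therefore fix one of them, $(S_k)$, and prove the lemma on the measurable set $T$ of parameters at which it occurs. Put $W_k:=E_{S_k}$. This flag does not depend on $t\in T$, and for each $t\in T$ it agrees almost everywhere with a function of $p_t$.

\step{Step 2. Tangency of infinite order.}
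Suppose that some index $l$ belongs to none of the $S_k$, and let $t\in T$. For almost every $\omega$ and $\PP^t_\omega\otimes\PP^t_\omega$-almost every pair, all derivatives of $\Delta$ at $t$ lie in $U_{l-1}(\omega)\oplus V_l(\omega)$, by~\eqref{eq:flag}. By analyticity, $\Delta$ takes its values in this subspace on all of $(-1,1)$. The same is then true of its Taylor polynomial of degree $N-1$ at the origin, which is $a_{\omega'_0}-a_{\omega''_0}$ by~\eqref{eq:selfaff}. Now (H2) forces $\omega'_0=\omega''_0$. So $\omega_0$ is determined by $p_t$, that is, $h_j(t)=0$.

From now on we assume that $W_k=\R^d$ for large $k$.

\step{Step 3. Independence of the leading terms.}
Let $Q_k(\omega)$ be the orthogonal projection onto $W_k(\omega)\cap W_{k-1}(\omega)^\perp$. We claim that for $t\in T$ and almost every $\omega$,
\begin{equation}\label{eq:full}
 \Spr\Bigl(\sum_{k\ge1}Q_k(\omega)\,g_t^{(k)};\ \PP^t_\omega\Bigr)=V(\omega)^\perp .
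\end{equation}
Here and below the sums are finite, and the linear maps are frozen at $\omega$.

Put $F_k:=E_{S_k\setminus S_{k-1}}$, so that $W_k=W_{k-1}\oplus F_k$. Let $\pi_k(\omega)$ be the projection onto $F_k(\omega)$ along the other Oseledets spaces. Then $\pi_k$ vanishes on $W_{k-1}$, and $A_{\omega_0}\pi_k(\sigma\omega)=\pi_k(\omega)A_{\omega_0}$. Consider
\[
 Y(\omega):=\Spr\Bigl(\sum_{k\ge1}\pi_k(\omega)\,g_t^{(k)};\ \PP^t_\omega\Bigr)\subset\bigoplus_{k\ge1}F_k(\omega).
\]
By~\eqref{eq:leibniz}, for $\eta^t_\omega\otimes\eta^t_\omega$-almost every pair,
\[
 A_{\omega_0}\sum_k\pi_k(\sigma\omega)\widetilde\Delta^{(k)}(t)=t^{-N}\sum_k\pi_k(\omega)\Delta^{(k)}(t)\in Y(\omega).
\]
In view of~\eqref{eq:cond}, $Y$ is an invariant subbundle, hence a sum of Oseledets spaces. Moreover, by the definition of $W_k^t$,
\[
 \pi_kY=\pi_k\Spr\bigl(g_t^{(k)};\PP^t_\omega\bigr)=\pi_kW_k=F_k\qquad\text{for all }k\ge1 .
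\]
A sum of Oseledets spaces with this property contains every $F_k$. So $Y=\bigoplus_kF_k$. The linear map $\sum_kQ_k\pi_k$ sends this space onto $V^\perp$. By~\eqref{eq:flag}, and because $Q_k\pi_k=Q_k$ on $W_k$, it sends $\sum_k\pi_k\Delta^{(k)}(t)$ to $\sum_kQ_k\Delta^{(k)}(t)$. This proves~\eqref{eq:full}.

\step{Step 4. Passing to a jet space.}
Disintegrate $\PP$ with respect to the map
\[
 \omega\mapsto\zeta=\bigl(\omega^-,(W_k(\omega))_{k\ge0}\bigr),
\]
and denote the conditional measures by $\PP_\zeta$. They do not depend on $t$. For each $\zeta$ choose, in a Borel way, an orthonormal basis $e_1,\dots,e_q$ of $V^\perp$ and integers $k_c\ge1$ with $e_c\in W_{k_c}\cap W_{k_c-1}^\perp$. Put
\[
 y_c(t,\omega'):=e_c\cdot g_t(\omega'),
\]
and let $Z_t$ and $b_t$ be as in Lemma~\ref{lem:jets}.

Fix $t\in T$. By Step~1, $\zeta$ is almost everywhere a function of $p_t$. So for almost every $\zeta$ the measures $\PP^t_\omega$ are also the conditional measures of $\PP_\zeta$ given $p_t$, or equivalently given $y(t,\cdot)$, since $\zeta$ fixes the past. By~\eqref{eq:flag} and $e_c\perp W_{k_c-1}$, the map $Z_t$ is almost everywhere constant for almost each of these measures. As $y(t,\cdot)$ is a part of $Z_t$, they are the conditional measures of $\PP_\zeta$ given $Z_t$. Finally, $b_t$ is the coordinate vector of $\sum_kQ_kg_t^{(k)}$ in the basis $(e_c)$, so~\eqref{eq:full} says that $\Spr(b_t;\PP^t_\omega)=\R^q$.

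By Fubini's theorem, for almost every $\zeta$ the measure $\PP_\zeta$ satisfies the hypothesis of Lemma~\ref{lem:jets} on $T$. We apply that lemma and use Fubini's theorem again. For almost every $t\in T$ we obtain that $(\pr_{V^\perp}\circ g_t)_\#\PP_\zeta$ is absolutely continuous for almost every $\zeta$. Almost every $\PP^-_\omega$ is an average of such measures $\PP_\zeta$, all with the same past and hence the same $V$. The lemma follows.
\end{proof}

Together with the Ledrappier--Young formula, the dichotomy gives the general form of our result.

\begin{theorem}\label{thm:general}
Assume \textup{(H1)} and \textup{(H2)}. Then the system $(t^NA,a(t))$ satisfies~\eqref{eq:meas} for almost every $t\in(0,1)$.
\end{theorem}

\begin{proof}
Fix $t$ for which Lemma~\ref{lem:dichotomy} holds for all $j$. The exponents of the system are $-\chi_l$, where $\chi_l:=-\lambda_l-N\log t>0$. Let $\theta_j$ be as in Theorem~\ref{thm:Feng}. Since $\dim V_j^\perp=n_j$, we have $\theta_j\le n_j$, and by the lemma $\theta_j=n_j$ whenever $h_j>0$.

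Suppose first that $h_s>0$. Then $\theta_j=n_j$ for all $j$, so $h_{l-1}-h_l=d_l\chi_l$ for all $l$. Thus $h(\PP)>\sum_ld_l\chi_l$, which means that the Lyapunov dimension exceeds $d$. Since $V_s=\{0\}$, the lemma shows that $(g_t)_\#\PP=\int(g_t)_\#\PP^-_\omega\dd\PP(\omega)$ is absolutely continuous. Hence~\eqref{eq:meas} holds.

Otherwise let $j\ge1$ be the first index with $h_j=0$. Then $h_{l-1}-h_l=d_l\chi_l$ for $l<j$, and
\[
 \dimH(g_t)_\#\PP=\theta_s=\theta_j=n_{j-1}+\frac{h(\PP)-\sum_{l<j}d_l\chi_l}{\chi_j}\in[n_{j-1},n_j].
\]
This says that $\theta_j$ is the zero of $h(\PP)+\Phi_{t^NA,\PP}$. So the Lyapunov dimension equals $\theta_s\le d$, and~\eqref{eq:meas} holds again.
\end{proof}

\begin{remark}\label{rmk:similar}
The theorem also applies when $\PP$ is a Bernoulli measure, the translations are distinct, and $A_i=r_iO_i$ with orthogonal matrices $O_i$ acting irreducibly on $\R^d$. Here $s=1$, so (H2) holds. To check (H1), let $P(\omega)$ be the orthogonal projection onto an invariant subbundle, so that $P(\omega)=O_{\omega_0}P(\sigma\omega)O_{\omega_0}^{-1}$. Let $P_{k,n}$ be its conditional expectation given $\omega_k,\dots,\omega_n$. For $k\le0\le n$, this identity shows that $P_{k,n}$ and $P_{k-1,n-1}$ have the same $L^2$-norm. Hence $P_{0,2n}$ and $P_{-2n-1,-1}$ have the same norm as $P_{-n,n}$, which tends to that of $P$. So $P$ is a function of the future and also of the past. It is therefore constant, and equals $0$ or $\mathrm{Id}$ by irreducibility.
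\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use Theorem~\ref{thm:general} with $N=1$. The spaces $E_l$ are lines, so (H1) holds by ergodicity. For fixed $\omega$, the tuples $a$ violating the condition in (H2) form a finite union of proper subspaces of $(\R^d)^m$. By Fubini's theorem (H2) holds for almost every $a$, which proves~(i). In case~(ii), (H2) follows from Lemma~\ref{lem:position}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
The set $K_{A,a}$ and the measure $\mu_{A,a}$ depend continuously on $A$. Their Hausdorff dimensions, the volume $\Lcal^d(K_{A,a})$, and the affinity and Lyapunov dimensions are Borel functions of $A$. So~\eqref{eq:set} and~\eqref{eq:meas} are Borel conditions. By integration in polar coordinates, it suffices to fix a Zariski dense $A$ with $\max_i\|A_i\|=1$ and to prove them for $(tA,a)$ and almost every $t\in(0,1)$. For~\eqref{eq:meas} this is Theorem~\ref{thm:main}(ii).

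To prove~\eqref{eq:set}, consider the $N$th iterate of $(tA,a)$. It has the same attractor, and consists of the maps
\[
 x\mapsto t^NA_ux+a_u(t),\qquad a_u(t):=\sum_{n=0}^{N-1}t^nA_{u_0}\cdots A_{u_{n-1}}a_{u_n},\qquad|u|=N .
\]
The polynomials $a_u$ are pairwise distinct, as one sees from the first position at which two words differ. Since $A^{(N)}$ is Zariski dense, every Bernoulli measure over this alphabet satisfies (H1) by property~(a), and (H2) by Lemma~\ref{lem:position}.

For each pair of rational numbers $\alpha\ge0$ and $\beta<\Psi_A(\alpha)$, take $N$ and $\PP'$ from Lemma~\ref{lem:approx}. Fix $t$ outside the countably many null sets that Theorem~\ref{thm:general} associates with these measures. Let $0\le\alpha<\dimA(tA)$ be rational. Then $\Psi_A(\alpha)+\alpha\log t>0$, so there is a rational $\beta$ with $-\alpha\log t<\beta<\Psi_A(\alpha)$. For the corresponding $N$ and $\PP'$,
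\[
 h(\PP')+\Phi_{t^NA^{(N)},\PP'}(\alpha)>N(\beta+\alpha\log t)>0 .
\]
Thus $K_{tA,a}$ carries a measure which satisfies~\eqref{eq:meas} and has Lyapunov dimension greater than $\alpha$. It follows that $\dimH K_{tA,a}\ge\min\{d,\alpha\}$, and that $\Lcal^d(K_{tA,a})>0$ if $\alpha\ge d$. Letting $\alpha$ increase to $\dimA(tA)$ and recalling Falconer's upper bound, we obtain~\eqref{eq:set}.
\end{proof}

\begin{thebibliography}{DMMPR25}

\bibitem[BHR19]{BHR19}
B.~B\'ar\'any, M.~Hochman, and A.~Rapaport. Hausdorff dimension of planar self-affine sets and measures. \emph{Invent. Math.}, 216:601--659, 2019.

\bibitem[BK17]{BK17}
B.~B\'ar\'any and A.~K\"aenm\"aki. Ledrappier--Young formula and exact dimensionality of self-affine measures. \emph{Adv. Math.}, 318:88--129, 2017.

\bibitem[BKK18]{BKK18}
B.~B\'ar\'any, A.~K\"aenm\"aki, and H.~Koivusalo. Dimension of self-affine sets for fixed translation vectors. \emph{J. Lond. Math. Soc.}, 98:223--252, 2018.

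\bibitem[BL85]{BL85}
P.~Bougerol and J.~Lacroix. \emph{Products of random matrices with applications to Schr\"odinger operators}. Birkh\"auser, 1985.

\bibitem[DGMV26]{DGMV26}
G.~De~Philippis, A.~Gervani, A.~Massaccesi, and D.~Vittone. $\mathcal A$-free measures and the rank-one theorem in Carnot groups. arXiv:2609.25895, 2026.

\bibitem[DMMPR25]{DMMPR25}
G.~De~Philippis, A.~Marchese, A.~Merlo, A.~Pinamonti, and F.~Rindler. On the converse of Pansu's theorem. \emph{Arch. Ration. Mech. Anal.}, 249, 2025.

\bibitem[DMR17]{DMR17}
G.~De~Philippis, A.~Marchese, and F.~Rindler. On a conjecture of Cheeger. In \emph{Measure theory in non-smooth spaces}, pages 145--155. De Gruyter Open, 2017.

\bibitem[DR16]{DR16}
G.~De~Philippis and F.~Rindler. On the structure of $\mathcal A$-free measures and applications. \emph{Ann. of Math.}, 184:1017--1039, 2016.

\bibitem[Edg92]{Edg92}
G.~A. Edgar. Fractal dimension of self-affine sets: some examples. \emph{Rend. Circ. Mat. Palermo (2) Suppl.}, 28:341--358, 1992.

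\bibitem[Erd39]{Erd39}
P.~Erd\H{o}s. On a family of symmetric Bernoulli convolutions. \emph{Amer. J. Math.}, 61:974--976, 1939.

\bibitem[Fal88]{Fal88}
K.~J. Falconer. The Hausdorff dimension of self-affine fractals. \emph{Math. Proc. Cambridge Philos. Soc.}, 103:339--350, 1988.

\bibitem[Fen23]{Fen23}
D.-J. Feng. Dimension of invariant measures for affine iterated function systems. \emph{Duke Math. J.}, 172:701--774, 2023.

\bibitem[Fol75]{Fol75}
G.~B. Folland. Subelliptic estimates and function spaces on nilpotent Lie groups. \emph{Ark. Mat.}, 13:161--207, 1975.

\bibitem[FS82]{FS82}
G.~B. Folland and E.~M. Stein. \emph{Hardy spaces on homogeneous groups}. Princeton University Press, 1982.

\bibitem[GM89]{GM89}
I.~Ya. Gol'dsheid and G.~A. Margulis. Lyapunov indices of a product of random matrices. \emph{Russian Math. Surveys}, 44(5):11--71, 1989.

\bibitem[Hoc14]{Hoc14}
M.~Hochman. On self-similar sets with overlaps and inverse theorems for entropy. \emph{Ann. of Math.}, 180:773--822, 2014.

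\bibitem[HR22]{HR22}
M.~Hochman and A.~Rapaport. Hausdorff dimension of planar self-affine sets and measures with overlaps. \emph{J. Eur. Math. Soc.}, 24:2361--2441, 2022.

\bibitem[JPS07]{JPS07}
T.~Jordan, M.~Pollicott, and K.~Simon. Hausdorff dimension for randomly perturbed self affine attractors. \emph{Comm. Math. Phys.}, 270:519--544, 2007.

\bibitem[JR21]{JR21}
T.~Jordan and A.~Rapaport. Dimension of ergodic measures projected onto self-similar sets with overlaps. \emph{Proc. Lond. Math. Soc.}, 122:191--206, 2021.

\bibitem[KK24]{KK24}
S.~Kittle and C.~Kogler. On absolute continuity of inhomogeneous and contracting on average self-similar measures. arXiv:2409.18936, 2024.

\bibitem[LPZ26]{LPZ26}
J.~Li, W.~Pan, and Z.~Zhang. Dimension of affine iterated function systems on $\R^d$. arXiv:2610.15485, 2026.

\bibitem[MS23]{MS23}
I.~D. Morris and C.~Sert. A variational principle relating self-affine measures to self-affine sets. Preprint, 2023.

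\bibitem[Rap24]{Rap24}
A.~Rapaport. On self-affine measures associated to strongly irreducible and proximal systems. \emph{Adv. Math.}, 449, 2024. arXiv:2212.07215.

\bibitem[Rap26]{Rap26}
A.~Rapaport. The exact overlaps conjecture for diagonal self-affine sets. arXiv:2612.02048, 2026.

\bibitem[Shm06]{Shm06}
P.~Shmerkin. Overlapping self-affine sets. \emph{Indiana Univ. Math. J.}, 55:1291--1331, 2006.

\bibitem[Shm14]{Shm14}
P.~Shmerkin. On the exceptional set for absolute continuity of Bernoulli convolutions. \emph{Geom. Funct. Anal.}, 24:946--958, 2014.

\bibitem[Sol95]{Sol95}
B.~Solomyak. On the random series $\sum\pm\lambda^n$ (an Erd\H{o}s problem). \emph{Ann. of Math.}, 142:611--625, 1995.

\bibitem[Sol98]{Sol98}
B.~Solomyak. Measure and dimension for some fractal families. \emph{Math. Proc. Cambridge Philos. Soc.}, 124:531--546, 1998.

\bibitem[Sol25]{Sol25}
B.~Solomyak. Fourier decay and absolute continuity for typical homogeneous self-similar measures in $\R^d$ for $d\ge3$. arXiv:2508.14698, 2025.

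\bibitem[S\'S23]{SS23}
B.~Solomyak and A.~\'Spiewak. Absolute continuity of self-similar measures on the plane. arXiv:2301.10620, 2023.

\bibitem[SSS18]{SSS18}
S.~Saglietti, P.~Shmerkin, and B.~Solomyak. Absolute continuity of non-homogeneous self-similar measures. \emph{Adv. Math.}, 335:60--110, 2018.

\bibitem[Ste69]{Ste69}
E.~M. Stein. Note on the class $L\log L$. \emph{Studia Math.}, 32:305--310, 1969.

\bibitem[Ste93]{Ste93}
E.~M. Stein. \emph{Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}. Princeton University Press, 1993.

\end{thebibliography}

\end{document}
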